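\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\def\Bbb{\mathbb}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newenvironment{rmk}{\mbox{ }\\{\bf Remark}\mbox{ }}{\hfill $\Box$\mbox{}\bigskip}
\numberwithin{equation}{section}

\begin{document}

\title[$G$-monopole classes and asymmetric smooth structures]{$G$-monopole classes and smooth structures with no finite group actions on 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The 4-manifold $(T^2\times S^2)\# m\Bbb CP_2\#(m+2)\overline{\Bbb CP}_2$ has an effective smooth circle action, and hence diffeomorphisms of every finite order. For every large $m$ divisible by 4, we find on it infinitely many smooth structures for which no nontrivial finite group acts smoothly and effectively. All of them are minimal symplectic.

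Diffeomorphisms of prime order at least 5 are excluded by an estimate for fixed surfaces which is independent of the order. Those of order 2 and 3 are excluded by averaging an equivariant index over a large family of $G$-monopole classes.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth closed oriented 4-manifold. A basic problem is to understand how the finite group actions on $X$ depend on its smooth structure. Gauge theory has shown that there are often many more smooth actions than topology predicts \cite{Ue, FSS, Sung, Miy, Bar}. One of the tools is the notion of a \emph{$G$-monopole class}, introduced by C. Sung \cite{Sung} following work of Y. Ruan \cite{Ruan}. It is the first Chern class of a $G$-equivariant Spin$^c$ structure whose Seiberg-Witten equations have a $G$-invariant solution for each $G$-invariant metric.

This paper is concerned with the opposite question, namely how much symmetry can be lost by changing the smooth structure. The extreme case is the following.
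\begin{defn}
A smooth closed manifold is called \emph{smoothly asymmetric} if the identity is its only diffeomorphism of finite order.
\end{defn}
Equivalently, no nontrivial compact Lie group acts on it smoothly and effectively, or every Riemannian metric on it has trivial isometry group.

The classical examples \cite{CRW, Blo} have no periodic homeomorphisms either, so that their asymmetry has nothing to do with the smooth structure. On a manifold with many topological symmetries, an exotic smooth structure was known to remove some of them. A. Assadi and D. Burghelea \cite{AB} showed that the connected sum of a torus and an exotic sphere has no smooth circle action, but it still has $\Bbb Z_p$-actions for infinitely many primes $p$. (See \cite{Chen2}.) In dimension 4, circle actions are destroyed in the same way \cite{Kot}, and W. Chen \cite{Chen1} showed that actions of arbitrarily large prime order may survive on a suitable exotic copy. The work closest to ours is that of W. Chen and S. Kwasik \cite{CK}, who found exotic $K3$ surfaces on which a number of the symmetry groups of the standard $K3$ surface cannot act.

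We show that all the symmetries can be removed at once, even when the standard smooth structure has a circle action :
\begin{thm}\label{main}
Let $m\geq 1400$ be divisible by 4. There exist infinitely many mutually non-diffeomorphic minimal symplectic 4-manifolds which are smoothly asymmetric and homeomorphic to
$$Y_m:=(T^2\times S^2)\ \#\ m\Bbb CP_2\ \#\ (m+2)\overline{\Bbb CP}_2.$$
\end{thm}
The circle acts on $T^2\times S^2$ by rotating $S^2$, and on $\Bbb CP_2$ and $\overline{\Bbb CP}_2$ fixing a line. Taking the connected sums at points of the fixed surfaces gives an effective smooth circle action on $Y_m$. Thus each manifold in the theorem has fundamental group $\Bbb Z^2$, a locally linear circle action, and a torsion-free diffeomorphism group. The diffeomorphisms are not assumed to preserve a symplectic form or any other structure. We know of no earlier example, in any dimension, of a smoothly asymmetric manifold homeomorphic to a manifold with a circle action.

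I. Mundet i Riera \cite{Mun} defines the discrete degree of symmetry as the largest $k$ such that $(\Bbb Z_r)^k$ acts effectively for arbitrarily large $r$, and asks in \cite[\S 5]{Mun} whether it can drop when the actions are required to be smooth. Theorem \ref{main} gives an answer.
\begin{cor}
There are smooth closed 4-manifolds whose discrete degree of symmetry is positive for continuous actions and zero for smooth actions.
\end{cor}

Let us outline the proof. As in \cite{CK}, we perform Fintushel-Stern knot surgeries along many tori with different knots, so that the basic classes control both the action on cohomology and the fixed surfaces. The main difficulty is that a single manifold has to exclude infinitely many primes. We prove a bound, independent of the prime, for the pairing of a basic class with a fixed surface. When the knots have large genus, it forces every fixed surface to be orthogonal to our tori. On the other hand one of these tori represents the cup product of the generators of $H^1$, and for $p\geq 5$ this forces some fixed surface to meet it. For $p=2,3$ the latter argument fails, and we use $G$-monopole classes instead. Our tori span almost half of $H^2$, and so they produce a very large family of such classes. Each of them must have a large equivariant index, whereas the mean square of the index over the family turns out to be small.

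We do not obtain a simply connected example. The reason is explained in the last remark.

\section{$\Bbb Z_p$-monopole classes}
In this section and the next, $X$ is a smooth closed oriented connected 4-manifold with torsion-free homology and $b_2^+(X)>1$. We identify $H_2(X;\Bbb Z)$ with $H^2(X;\Bbb Z)$, and a Spin$^c$ structure with its first Chern class. The Seiberg-Witten polynomial is
$$SW_X=\sum_c SW_X(c)\,e^c\in \Bbb Z[H^2(X;\Bbb Z)],$$
where $c$ runs over the classes with $c^2=2\chi(X)+3\sigma(X)$, and $c$ is called basic if $SW_X(c)\ne 0$. We will use the following standard results.

\begin{enumerate}
\item[(S1)] (\cite{Mor}) $SW_X(-c)=(-1)^{(\chi+\sigma)/4}SW_X(c)$. An orientation-preserving diffeomorphism $\tau$ satisfies $\tau^*SW_X=\epsilon(\tau)SW_X$, where $\epsilon(\tau)=\pm1$ is its effect on the orientation of $H^1(X;\Bbb R)\oplus H^2_+(X;\Bbb R)$.

\item[(S2)] (\cite{Tau1,Tau2}) A symplectic $X$ is of simple type, and its canonical class $K$ has $SW_X(K)=\pm1$. If $X$ is minimal, then $K$ is a sum, with positive multiplicities, of embedded symplectic surfaces of positive genus.

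\item[(S3)] (\cite{KM,MST,OS}) If $X$ is symplectic, $c$ is a basic class, and $\Sigma\subset X$ is any smoothly embedded connected oriented surface of genus $g$, then
$$\Sigma^2+|c\cdot\Sigma|\leq\max(2g-2,0).$$
The case of genus 0 follows from that of genus 1 by adding a trivial handle.

\item[(S4)] (\cite{FS1,MT,Tau3}) Let $T\subset X$ be a homologically nontrivial torus with $T^2=0$, and let $\nu$ denote a tubular neighborhood. A knot surgery replaces $\nu T$ by $S^1\times(S^3-\nu\kappa)$ so that the longitude of the knot $\kappa$ goes to the meridian of $T$. It preserves the cohomology ring, and multiplies $SW_X$ by $\Delta_\kappa(e^{2T})$, where $\Delta_\kappa$ is the symmetrized Alexander polynomial. The fiber sum with $T^2\times T^2$ along $T=T^2\times\{pt\}$ multiplies $SW_X$ by $\pm(e^T-e^{-T})^2$.
\end{enumerate}

Let $G=\Bbb Z_p$ for a prime $p$ act on $X$ smoothly, effectively, and preserving the orientation. The $G$-equivariant complex line bundles are classified by $H^2_G(X;\Bbb Z)$. By the spectral sequence of the Borel fibration,
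\begin{equation}\label{kernel}
|\ker (H^2_G(X;\Bbb Z)\rightarrow H^2(X;\Bbb Z))|\leq p\cdot|H^1(G;H^1(X;\Bbb Z))|.
\end{equation}
In particular the action has only finitely many lifts to a given Spin$^c$ structure, up to isomorphism. For each lift, the moduli space of $G$-invariant solutions has virtual dimension
\begin{equation}\label{dim}
2\,\textrm{ind}^GD+b_1(X)^G-b_2^+(X)^G-1,
\end{equation}
where $\textrm{ind}^GD$ is the complex index of the Dirac operator on invariant spinors. Its irreducible part is cut out transversally for a generic invariant perturbation \cite[\S 2]{Sung}.

The next lemma is a form of the mod $p$ vanishing theorem of F. Fang \cite{Fang} and N. Nakamura \cite{Nak}. We include a proof of the case we need.
\begin{lem}\label{monopole}
Let $c$ be a $G$-invariant class with $c^2>0$ and $SW_X(c)\not\equiv0$ mod $p$. Then the action has a lift to the Spin$^c$ structure $c$ for which (\ref{dim}) is nonnegative. Moreover every fixed surface of $G$ is orientable.
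\end{lem}
\begin{proof}
Take an invariant metric and a small invariant perturbation. Since $c^2>0$, there are no reducible solutions. The group acts on the space $\mathcal B^*$ of irreducible configurations modulo gauge, preserving the compact moduli space $\mathfrak M$. If $[A,\Phi]$ is a fixed point, each element of $G$ has a unique lift fixing $(A,\Phi)$, and by uniqueness these lifts form an action. Thus $\mathfrak M^G$ is the union of the $G$-monopole moduli spaces of the finitely many lifts.

If no lift has nonnegative virtual dimension, a generic invariant perturbation makes $\mathfrak M^G$ empty. Then $G$ acts freely on an invariant neighborhood of $\mathfrak M$ in $\mathcal B^*$, and the equations descend to a Fredholm section over the quotient of this neighborhood. Make it transverse by a small finite-dimensional perturbation, and pull it back. We find that $SW_X(c)$ is a signed count of free orbits of points. For odd $p$ the signs are constant along an orbit, and for $p=2$ they do not matter. So $SW_X(c)\equiv 0$ mod $p$, a contradiction.

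For odd $p$, the rotation orients the normal bundle of a fixed surface. For $p=2$, the lifted involution acts on the spinors along a fixed surface as Clifford multiplication by $\sqrt{-1}\,e_1e_2$ for an orthonormal normal frame $e_1,e_2$. This singles out an orientation of the normal bundle.
\end{proof}
The same argument with no perturbation shows that $c$ is a $G$-monopole class, if the lift is allowed to depend on the metric.

\section{Fixed surfaces and basic classes}
Let $G=\Bbb Z_p$ be as above with a generator $\tau$, and put $\zeta=e^{2\pi \sqrt{-1}/p}$. Throughout this section we suppose that all the fixed surfaces are orientable, which is automatic for odd $p$. The fixed point set consists of $N$ isolated points $x$, where $\tau$ acts as $(\zeta^{a_x},\zeta^{b_x})$, and connected surfaces $\Sigma_1,\cdots,\Sigma_l$ of genera $g_i$, on whose normal bundles $\tau$ acts as $\zeta^{r_i}$. Let $\beta(X)$ be the sum of the Betti numbers of $X$.

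The Smith inequality \cite{AP}, the Lefschetz formula, and the $G$-signature theorem \cite{AS} read
\begin{align}
&N+\sum_i(2+2g_i)\leq\beta(X),\label{smith}\\
&N+\sum_i(2-2g_i)=\sum_k(-1)^k\,\textrm{tr}(\tau^*|H^k(X;\Bbb R)),\label{lef}\\
&\textrm{Sign}(\tau)=-\sum_x\cot\frac{\pi a_x}{p}\cot\frac{\pi b_x}{p}+\sum_i\Sigma_i^2\csc^2\frac{\pi r_i}{p}.\label{sign}
\end{align}
We also use the localization formula \cite{AP}. Let $u\in H^1(BG;\Bbb Z_p)$ and $v\in H^2(BG;\Bbb Z_p)$ be the standard generators. For $z\in H^4_G(X;\Bbb Z_p)$,
\begin{equation}\label{loc}
\int_Xz=\sum_x\frac{z|_x}{a_xb_xv^2}+\sum_i\int_{\Sigma_i}\frac{z|_{\Sigma_i}}{r_iv+e(\nu\Sigma_i)}
\end{equation}
in $H^*(BG;\Bbb Z_p)[v^{-1}]$. When there is a fixed point, the Borel fibration has a section, and so no differential of its spectral sequence hits the bottom row.

The point of the following estimate is that it does not involve $p$.
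\begin{lem}\label{bound}
If $X$ is symplectic, then $|c\cdot\Sigma_i|\leq3\beta(X)$ for every basic class $c$ and every $i$.
\end{lem}
\begin{proof}
Let $i=1$, and choose the generator $\tau$ so that $r_1=1$. Every trigonometric coefficient in (\ref{sign}) has absolute value at most $\csc^2(\pi/p)$, which is at least 1 and is the coefficient of $\Sigma_1^2$. Also $|\textrm{Sign}(\tau)|\leq b_2(X)$, and $\Sigma_j^2\leq2g_j$ for all $j$ by (S3). Dividing (\ref{sign}) by $\csc^2(\pi/p)$ and using (\ref{smith}), we get
$$\Sigma_1^2\geq-b_2(X)-N-\sum_{j\ne1}2g_j\geq-2\beta(X).$$
Now (S3) gives $|c\cdot\Sigma_1|\leq2g_1+2\beta(X)\leq3\beta(X)$.
\end{proof}

In the other direction, a cup product can force a fixed surface to exist.
\begin{lem}\label{cup}
Suppose that $\chi(X)\ne0$ and that $H^1(X;\Bbb Z)$ has a basis $y_1,y_2$ such that $F=y_1y_2$ is a nonzero primitive class. If $p$ is odd and $G$ acts trivially on $H^*(X;\Bbb Z)$, then $F\cdot\Sigma_i\ne0$ for some $i$.
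\end{lem}
\begin{proof}
By (\ref{lef}) there is a fixed point. Consider the spectral sequence with $E_2=H^*(BG;\Bbb Z_p)\otimes H^*(X;\Bbb Z_p)$. The classes $y_1,y_2$ survive, because nothing hits the bottom row. The top class of $X$ also survives, being the restriction of the equivariant Thom class of a fixed point.

Take $A\in H^2(X;\Bbb Z)$ with $A\cdot F=1$, and write $d_2A=v\otimes(k_1y_1+k_2y_2)$. Then
$$0=d_2(A^2)=2v\otimes A(k_1y_1+k_2y_2).$$
Multiplying by $y_1$ and by $y_2$ gives $k_1=k_2=0$ in $\Bbb Z_p$. Since $d_3A$ lies in the bottom row, $A$ survives too.

Apply (\ref{loc}) to the product $z=\hat A\hat y_1\hat y_2$ of equivariant lifts. The left side is 1. Since $p$ is odd, $u^2=0$. At an isolated fixed point both $\hat y_j$ are multiples of $u$, so that $z|_x=0$. On $\Sigma_i$ we have
$$\hat y_1\hat y_2=F|_{\Sigma_i}+u\eta,\qquad \hat A=w_iv+u\eta'+A|_{\Sigma_i}$$
for some $\eta,\eta'\in H^1(\Sigma_i;\Bbb Z_p)$ and $w_i\in\Bbb Z_p$, and hence $z|_{\Sigma_i}=w_iv(F|_{\Sigma_i}+u\eta)$. Therefore
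$$1\equiv\sum_i\frac{w_i}{r_i}\,F\cdot\Sigma_i\quad\textrm{mod}\ p,$$
which proves the lemma.
\end{proof}

\section{The manifolds of Theorem \ref{main}}
Write $m=2h+2$, so that $h$ is odd and $h\geq699$. We construct our manifolds in three steps by symplectic sums \cite{Go}. By M. Usher \cite{Ush}, a symplectic sum of two minimal symplectic 4-manifolds along a surface of positive genus is minimal, provided that neither is an $S^2$-bundle.

We will also use an observation of R. Gompf \cite{Go}. Finitely many disjoint homologically nontrivial Lagrangian tori become symplectic after a small perturbation of the symplectic form. Indeed, one takes a closed 2-form with nonzero integral on each torus, changes it by an exact form so that it restricts to an area form on each, and adds a small multiple of it.

\medskip

For the first step, let $P^\circ$ be the fiber of a fibered knot of genus $h$ in $S^3$. Extend its monodromy by the identity to an area-preserving diffeomorphism $\phi$ of the closed surface $P=P^\circ\cup D^2$. Let $C$ be a closed surface of genus 2, and $C'\subset C$ a one-holed torus containing two simple closed curves $\alpha,\alpha^*$ which meet once. Take a map $C\rightarrow S^1$ which is constant on $C'$ and surjective on $\pi_1$, and let $M\rightarrow C$ be the pull-back of the mapping torus of $\phi$.

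Then $M$ is aspherical with $\chi(M)=4h-4$, and $\sigma(M)=0$ because the bundle extends over a handlebody. The sum of the area forms of $C$ and $P$ is a symplectic form on $M$. The center of $D^2$ gives a symplectic section $S$ with $S^2=0$.

S. Baldridge and P. Kirk \cite{BK} constructed a minimal symplectic 4-manifold $Z$ homeomorphic to $\Bbb CP_2\#3\overline{\Bbb CP}_2$, containing a symplectic surface $S'$ of genus 2 with trivial normal bundle and simply connected complement. Define
$$X_0:=M\#_{S=S'}Z.$$
It is minimal, with $\chi(X_0)=4h+6$ and $\sigma(X_0)=-2$. Its canonical class $K$ has $K^2=8h+6$. It contains $C'\times P^\circ$, in which the products of curves are Lagrangian tori. (A fibered knot is used to kill the fundamental group of a fiber in a similar way in \cite{FS2}.)

\begin{lem}\label{X0}
$X_0$ is simply connected, and $SW_{X_0}=\pm(e^K+e^{-K})$.
\end{lem}
\begin{proof}
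We have $\pi_1(M-\nu S)=\pi_1(P^\circ)\rtimes\pi_1(C)$, and gluing in $Z-\nu S'$ kills $\pi_1(C)$. So $\pi_1(X_0)$ is a quotient of $\pi_1(P^\circ)$ in which $\phi_*(w)=w$ for all $w$. These relations present the quotient of the knot group by its meridian, which is trivial. It follows that $b_2^+(X_0)=2h+1$.

The tori $\alpha\times\gamma$ and $\alpha^*\times\gamma$ for simple closed curves $\gamma\subset P^\circ$ span a unimodular sublattice of signature $(2h,2h)$. By (S3), every basic class $c$ lies in its orthogonal complement, which has signature $(1,3)$. Applying (S3) to the symplectic surfaces in (S2) gives $|c\cdot K|\leq K^2$. Since $c^2=K^2>0$, the reverse Cauchy-Schwarz inequality shows that $c=\pm K$. The two coefficients are equal by (S1), because $(\chi+\sigma)/4=h+1$ is even.
\end{proof}

For the second step, take simple closed curves $\gamma_1,\cdots,\gamma_{2h}$ forming a basis of $H_1(P^\circ;\Bbb Z)$, and simple closed curves $\gamma_i'$ homologous to $\gamma_i+\gamma_{i+1}$. Using a different parallel copy of $\alpha$ each time, we get disjoint Lagrangian tori
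$$F=\alpha\times\gamma_1,\qquad T_i=\alpha\times\gamma_i\ \ (1\leq i\leq2h),\qquad T_i'=\alpha\times\gamma_i'\ \ (1\leq i<2h).$$
Make them symplectic, and let $X_1$ be the symplectic sum of $X_0$ and $F\times T^2$ along $F$ with the product framing. Thus
$$X_1=(X_0-\nu F)\cup(\alpha\times\gamma_1\times T^\circ),$$
where $T^\circ$ is a flat torus with a small disk removed.

Take closed geodesics $\ell_1,\ell_2,\ell_3\subset T^\circ$ in the classes $(1,0),(0,1),(1,1)$, and distinct points $s_1,s_2,s_3\in\gamma_1$. Then
$$R_k=\alpha\times\{s_k\}\times\ell_k\qquad(k=1,2,3)$$
are disjoint Lagrangian tori. Let $\mathcal T$ be the collection of all the $T_i$, $T_i'$, and $R_k$. In homology,
$$F=T_1,\qquad T_i'=T_i+T_{i+1},\qquad R_3=R_1+R_2.$$
Define the isotropic subgroups
$$B:=\langle T_1,\cdots,T_{2h}\rangle\ \subset\ W:=B+\langle R_1,R_2\rangle\ \subset\ H_2(X_1;\Bbb Z).$$
Since $K\cdot F=0$, the class $K$ is represented in $X_0-\nu F$. It defines a class in $X_1$, still denoted by $K$, because the rim tori of $F$ bound in $F\times T^\circ$. This class is orthogonal to $W$.

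\begin{lem}\label{X1}
$\pi_1(X_1)=\Bbb Z^2$, and the product of two generators of $H^1(X_1;\Bbb Z)$ is $\pm F$. The classes $T_1,\cdots,T_{2h},R_1,R_2$ are part of a basis of $H_2(X_1;\Bbb Z)$.
\end{lem}
\begin{proof}
Take a curve $\gamma^*\subset P^\circ$ meeting $\gamma_1$ once. The torus $\alpha^*\times\gamma^*$ meets $F$ once, so the meridian of $F$ is a commutator of $\alpha^*\times\{pt\}$ and another loop. The first loop can be moved into $Z-\nu S'$ without crossing $F$, because $P^\circ-\gamma_1$ is connected. Hence the meridian is trivial, and $X_0-\nu F$ is simply connected. By van Kampen's theorem, $\pi_1(X_1)=\pi_1(T^2)$.

The projection to $T^\circ$ extends to a map $X_1\rightarrow T^2$ sending $X_0-\nu F$ into the removed disk. It is an isomorphism on $\pi_1$ and has $F$ as a regular fiber. This gives the cup product.

Classes dual to the $T_i$ are obtained from tori $\alpha^*\times\gamma$ by replacing their intersections with $\nu F$ by copies of $T^\circ$. The tori $\{pt\}\times\gamma_1\times\ell_2$ and $\{pt\}\times\gamma_1\times\ell_1$ are dual to $R_1$ and $R_2$, and are disjoint from the $T_i$. This proves the last assertion.
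\end{proof}

In particular every torus in $\mathcal T$ is primitive in homology, and we may make the $R_k$ symplectic as well.

For the last step we use the $(2,q)$ torus knots for odd primes $q$. They are fibered, with Alexander polynomial
$$\Delta_q(t)=\pm\sum_{|k|\leq(q-1)/2}(-t)^k.$$
Up to a unit, $\Delta_q(t^2)$ is the cyclotomic polynomial $\Phi_{4q}(t)$. The group ring of a lattice is a unique factorization domain, in which $\Phi_{4q}(e^w)$ is irreducible for each primitive vector $w$ and determines $\pm w$. For a 4-manifold $Y$ with $SW_Y\ne0$, let $n_q(Y)$ be the number of irreducible factors of $SW_Y$ of this form, counted with multiplicity. It vanishes for all large $q$.

Choose mutually distinct primes $q_T$ for $T\in\mathcal T$ such that
\begin{enumerate}
\item[(a)] $q_T>3(4h+14)+1$,
\item[(b)] $n_{q_T}$ vanishes on $X_1$ and on its four connected regular 3-fold covers,
\item[(c)] $q_{T_i}\geq3+\sum_jq_{T_j'}$ for $2\leq i\leq2h$.
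\end{enumerate}
Condition (b) can be met because these five manifolds are symplectic. Let $X$ be obtained from $X_1$ by a knot surgery along each $T\in\mathcal T$ with the $(2,q_T)$ torus knot, \emph{where the meridian of the knot is glued to the $\alpha$-direction of $T$}.

We identify the cohomology rings of $X$ and $X_1$. The homology is torsion-free, and
\begin{equation}\label{betti}
b_1(X)=2,\quad b_2^+(X)=2h+3,\quad b_2^-(X)=2h+5,\quad\beta(X)=4h+14.
\end{equation}
By (S4) and Lemma \ref{X0},
\begin{equation}\label{SW}
SW_X=\pm(e^K+e^{-K})\,Q,\qquad Q=(e^{T_1}-e^{-T_1})^2\prod_{T\in\mathcal T}\Delta_{q_T}(e^{2T}).
\end{equation}

\begin{thm}\label{homeo}
$X$ is a minimal symplectic 4-manifold homeomorphic to $Y_m$. Varying the primes gives infinitely many diffeomorphism types.
\end{thm}
\begin{proof}
A knot surgery with a nontrivial fibered knot along a symplectic torus is a symplectic sum with an aspherical manifold \cite{FS1}. So $X$ is minimal symplectic. We have $n_{q_T}(X)>0$, while $n_q$ of a given manifold vanishes for large $q$. This proves the second assertion.

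Next we compute $\pi_1(X)$. By construction $X_1$ contains $\alpha\times V$, where the connected 3-manifold $V$ is obtained from $[0,1]\times P^\circ$ by replacing a neighborhood of a copy of $\gamma_1$ with $\gamma_1\times T^\circ$. The tori in $\mathcal T$ are the products of $\alpha$ with the components of a link in $V$. The complement of this link is connected. Hence each loop $\alpha\times\{pt\}$ can be moved into the simply connected piece $Z-\nu S'$ without crossing the tori. It follows that all the knot groups die in $\pi_1(X)$. The only effect of each glued piece is then to kill the meridian of its torus, and so $\pi_1(X)=\pi_1(X_1)=\Bbb Z^2$.

The form on $[S']^\perp/[S']$ is unimodular of rank 2 and signature $-2$, and hence odd. So $Z-\nu S'\subset X$ contains a spherical class of odd square, and the universal cover of $X$ is not spin. The same holds for $Y_m$, which has the same fundamental group, Euler characteristic, and signature as $X$.

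The oriented bordism group $\Omega_4(T^2)=\Bbb Z$ is detected by the signature. By M. Kreck's theorem \cite[Theorem C]{Kre}, $X$ and $Y_m$ therefore become diffeomorphic after adding equally many copies of $S^2\times S^2$. By the cancellation theorem of D. Crowley and J. Sixt \cite[Theorem 1.1]{CS}, two such 4-manifolds with fundamental group $\Bbb Z^2$ are already homeomorphic if one of them splits off four copies of $S^2\times S^2$. (See also \cite{Khan}.) This is the case for $Y_m$, because $2\Bbb CP_2\#\overline{\Bbb CP}_2=\Bbb CP_2\#(S^2\times S^2)$.
\end{proof}

\section{Knot surgeries and the action on cohomology}
From now on $X$ is the manifold constructed above, and $\tau$ is a diffeomorphism of $X$ of prime order $p$ generating a group $G$. It preserves the orientation, since $\sigma(X)\ne0$.

\begin{lem}\label{action}
$\tau^*$ fixes $K$ and every element of $B$, and it acts on $\langle R_1,R_2\rangle$ as $\pm1$.
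\end{lem}
\begin{proof}
By (\ref{SW}) and (b), for each $T\in\mathcal T$ the polynomial $\Phi_{4q_T}(e^T)$ is the only irreducible factor of $SW_X$ of the form $\Phi_{4q_T}(e^w)$. Hence $\tau^*T=\pm T$. The relations $T_i'=T_i+T_{i+1}$ and $R_3=R_1+R_2$ show that $\tau^*$ acts on each of $B$ and $\langle R_1,R_2\rangle$ by a single sign.

To find the sign on $B$, take $0\ne\xi\in H^1(X;\Bbb Z_3)$, and let $X_\xi$ and $X_{1,\xi}$ be the associated covers of $X$ and $X_1$. Since the knot groups die in $\pi_1(X)$, the manifold $X_\xi$ is obtained from $X_{1,\xi}$ by knot surgeries with the same knots along all the lifted tori. These tori are symplectic, and hence nonzero in homology. The torus $R_k$ has three lifts if $\xi(\ell_k)=0$, and one otherwise. Each of them is primitive, since it has a dual torus as in Lemma \ref{X1}. Any other $T\in\mathcal T$ contributes only factors $\Phi_d(e^w)$ with $q_T|d$. By (S4) and (b),
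$$n_{q_{R_k}}(X_\xi)=\left\{\begin{array}{ll}3&\textrm{if }\xi(\ell_k)=0\\ 1&\textrm{otherwise.}\end{array}\right.$$
Now $\tau$ lifts to an orientation-preserving diffeomorphism $X_{\tau^*\xi}\rightarrow X_\xi$. So $\tau^*$ preserves the three distinct lines $\{\xi(\ell_k)=0\}$ in $H^1(X;\Bbb Z_3)$, and is a scalar there. Its determinant on $H^1(X;\Bbb Z)$ is thus congruent to 1 mod 3, and so equal to 1. By Lemma \ref{X1}, $\tau^*$ fixes $F=T_1$, and therefore all of $B$.

To find $\tau^*K$ we use the homology orientation, as S. Donaldson \cite{Don} did for the $K3$ surface. Each factor of $Q$ is symmetric, so that $\tau^*Q=Q$. By (S1),
$$e^{\tau^*K}+e^{-\tau^*K}=\epsilon(\tau)(e^K+e^{-K}).$$
Hence $\epsilon(\tau)=1$ and $\tau^*K=\delta K$ with $\delta=\pm1$. The invariant isotropic subspace $W\otimes\Bbb R$ has dimension $b_2^+(X)-1$, and $K$ spans a positive line in $W^\perp/W$. As a representation of $G$, we thus have $H^2_+(X;\Bbb R)\cong(W\otimes\Bbb R)\oplus\Bbb RK$. The determinants of $\tau^*$ on $W$ and on $H^1$ are both 1, and so $\delta=\epsilon(\tau)=1$.
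\end{proof}

\begin{lem}\label{orth}
If all the fixed surfaces of $\tau$ are orientable, then they are orthogonal to $B$.
\end{lem}
\begin{proof}
The Newton polytope of $SW_X$ is the Minkowski sum of those of the factors in (\ref{SW}), each of which contains the origin. So it contains $(q_T-1)T$ for every $T\in\mathcal T$. For a fixed surface $\Sigma$, Lemma \ref{bound} gives
$$(q_T-1)|T\cdot\Sigma|\leq3(4h+14).$$
By (a), $T\cdot\Sigma=0$.
\end{proof}

The following lemma provides the family of $G$-monopole classes. Put $B':=\langle T_2,\cdots,T_{2h}\rangle$.
\begin{lem}\label{family}
There exists a $G$-invariant class $c_0\in K+W$ such that
$$SW_X\Big(c_0+2\sum_{i=2}^{2h}k_iT_i\Big)\not\equiv0\quad\textrm{mod}\ p$$
whenever all $k_i\in\{0,\pm1\}$.
\end{lem}
\begin{proof}
Write $Q=Q_BQ_R$, where $Q_R$ is the product of the three factors belonging to the $R_k$. Since $W=B\oplus\langle R_1,R_2\rangle$ and $2K\notin W$, the coefficients of $SW_X$ on $K+W$ are, up to sign, products of a coefficient of $Q_B$ and one of $Q_R$.

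If $p$ is odd, $\tau^*$ fixes $R_1$ and $R_2$. We take a vertex of the Newton polytope of $Q_R$, whose coefficient is $\pm1$. If $p=2$, we take the constant term of $Q_R$. It is odd, because $Q_R$ is symmetric and the sum of its coefficients is $\pm1$.

Put $t_i=e^{2T_i}$. The coefficient of the highest power of $t_1$ in $Q_B$ is
$$E(t_2,\cdots,t_{2h})\prod_{i=2}^{2h}\Delta_{q_{T_i}}(t_i),\qquad E=\pm t_2^{(q_{T_1'}-1)/2}\prod_{j=2}^{2h-1}\Delta_{q_{T_j'}}(t_jt_{j+1}).$$
By (c), every exponent of $t_i$ in $E$ has absolute value at most $(q_{T_i}-1)/2-1$. Hence for $|k_i|\leq1$, the coefficient of $\prod t_i^{k_i}$ in this product is $\pm E(-1,\cdots,-1)=\pm1$.
\end{proof}

\section{Nonexistence of finite group actions}
By Theorem \ref{homeo}, it remains to show that the diffeomorphism $\tau$ of the previous section cannot exist.

\begin{thm}\label{large}
$X$ has no diffeomorphism of prime order $p\geq5$.
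\end{thm}
\begin{proof}
A nontrivial rational representation of $G$ has dimension at least 4. So $G$ acts trivially on $H^1$ and $H^3$. By Lemma \ref{action} it acts trivially on $W$, and hence on its dual $H^2/W^\perp$. The lattice $W^\perp/W$ has rank 4 and contains the nonzero invariant vector $K$, so $G$ acts trivially on it too. Therefore $G$ acts trivially on $H^*(X;\Bbb Z)$.

Lemma \ref{cup} now gives a fixed surface $\Sigma$ with $T_1\cdot\Sigma=F\cdot\Sigma\ne0$. This contradicts Lemma \ref{orth}.
\end{proof}

\begin{thm}\label{small}
$X$ has no diffeomorphism of order $p=2$ or $3$.
\end{thm}
\begin{proof}
The classes in Lemma \ref{family} are $G$-invariant and have square $8h+6>0$, so that Lemma \ref{monopole} applies to all of them. In particular the fixed surfaces are orientable, and they are orthogonal to $B$ by Lemma \ref{orth}. We use the notation of Section 3.

The invariant part of $H^2(X;\Bbb R)$ is nondegenerate and contains $B$. So it contains a subspace of signature $(2h,2h)$, whose orthogonal complement in $H^2(X;\Bbb R)$ has dimension 8. It also contains the positive class $K\in B^\perp$. Consequently
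\begin{equation}\label{eight}
\textrm{rank}(\tau^*-1)|_{H^2}\leq8,\qquad|\textrm{Sign}(\tau)|\leq8,\qquad b_2^+(X)^G\geq2h+1,
\end{equation}
and the right side of (\ref{lef}) is at least $2-4+(4h-8)=4h-10$. Thus there are fixed points, and comparing with (\ref{smith}) gives
\begin{equation}\label{count}
N+2l\leq4h+14,\qquad\sum_ig_i\leq6.
\end{equation}

Let $\mathcal L$ be the group of $G$-equivariant line bundles $L$ with $c_1(L)\in B'$. The map $c_1:\mathcal L\rightarrow B'$ is surjective, because both $c_0$ and $c_0+2T_i$ admit lifts of the action. Its kernel has at most 9 elements by (\ref{kernel}), since $H^1(G;\Bbb Z^2)$ has order at most 4 for $p=2$ and at most 3 for $p=3$. Let $\tau$ act on $L$ as $\zeta^{w_x(L)}$ over $x$, and as $\zeta^{w_i(L)}$ over $\Sigma_i$. The weights $w_x$ and $w_i$ are homomorphisms from $\mathcal L$ to $\Bbb Z_p$. We divide the isolated fixed points into \emph{clusters}, putting $x$ and $x'$ in the same cluster when $w_x=w_{x'}$ on $\mathcal L$.

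\begin{lem}\label{cluster}
Every cluster has at most 36 points.
\end{lem}
\begin{proof}
Take a cluster with $s$ points, and let $\mathcal L'\subset\mathcal L$ consist of the bundles with weight 0 on it. Tensoring with characters of $G$ shows that $c_1:\mathcal L'\rightarrow B'$ is still surjective. Let
$$w:\mathcal L'\rightarrow\Bbb Z_p^{N-s}\oplus\Bbb Z_p^l$$
record the weights at the other isolated points and along the surfaces. We estimate the dimension of its image in two ways.

Every $L\in\mathcal L$ has degree 0 on $\Sigma_i$, so its equivariant first Chern class restricts to $w_i(L)v$ there. For $L,L'\in\mathcal L'$, formula (\ref{loc}) gives
$$0=c_1(L)\cdot c_1(L')\equiv\sum_x\frac{w_x(L)w_x(L')}{a_xb_x}-\sum_i\frac{w_i(L)w_i(L')}{r_i^2}\Sigma_i^2\quad\textrm{mod}\ p.$$
Thus $\textrm{Im}\,w\cap\Bbb Z_p^{N-s}$ is totally isotropic for a nondegenerate bilinear form on $\Bbb Z_p^{N-s}$. By (\ref{count}),
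$$\dim\textrm{Im}\,w\leq\frac{N-s}{2}+l\leq2h+7-\frac s2.$$

On the other hand, if $w(L)=0$, then the equivariant first Chern class of $L$ vanishes on the fixed point set. By (\ref{loc}), $c_1(L)$ is orthogonal mod $p$ to the image of $H^2_G(X;\Bbb Z_p)$ in $H^2(X;\Bbb Z_p)$. Since there is a fixed point, this image is the kernel of
$$d_2:H^2(X;\Bbb Z_p)^G\rightarrow H^2(G;H^1(X;\Bbb Z_p)).$$
The target has dimension at most 2, and so by (\ref{eight}) the image has codimension at most $8+2$. Hence $c_1(\ker w)$ spans a subspace of dimension at most 10 in $H^2(X;\Bbb Z_p)$. As $B'$ is a direct summand of rank $2h-1$, we obtain
$$\dim\textrm{Im}\,w\geq2h-11.$$
The two estimates give $s\leq36$.
\end{proof}

Fix an equivariant Spin$^c$ structure $\mathfrak s_0$ with first Chern class $c_0$. For $L\in\mathcal L$, let $I(L)$ be the trace of $\tau$ on the index of the Dirac operator of $\mathfrak s_0\otimes L$. Since $L$ has degree 0 on the fixed surfaces, the equivariant index theorem \cite{AS} gives
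$$I(L)=J(L)+\sum_i\mu_i\zeta^{w_i(L)},\qquad J(L):=\sum_x\lambda_x\zeta^{w_x(L)},$$
where $\lambda_x$ and $\mu_i$ are the local contributions for $\mathfrak s_0$. For $p=2,3$ they satisfy
\begin{align*}
|\lambda_x|&=\frac1{4\sin^2(\pi/p)}\leq\frac13,\\
|\mu_i|&\leq\frac{|c_0\cdot\Sigma_i|}{4\sin(\pi/p)}+\frac{|\Sigma_i^2|\cos(\pi/p)}{4\sin^2(\pi/p)}\leq\frac{|c_0\cdot\Sigma_i|}3+\frac{|\Sigma_i^2|}6.
\end{align*}

\begin{lem}\label{surface}
$\sum_i|\mu_i|\leq\frac h2+17$.
\end{lem}
\begin{proof}
Let $n$ be the sum of $|\Sigma_i^2|$ over the fixed surfaces of negative square. By (S3), $\Sigma_i^2+|c_0\cdot\Sigma_i|\leq2g_i$. With (\ref{count}), this shows that the positive squares add up to at most 12, and that both $\sum|c_0\cdot\Sigma_i|$ and $\sum|\Sigma_i^2|$ are at most $n+12$. So $\sum|\mu_i|\leq(n+12)/2$.

For $p=2$, (\ref{sign}) and (\ref{eight}) give $\sum\Sigma_i^2\geq-8$. For $p=3$, they give
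$$\frac43\sum_i\Sigma_i^2\geq-8-\frac N3,$$
so that $\sum\Sigma_i^2\geq-h-10$ by (\ref{count}). In both cases $n\leq h+22$, and the lemma follows.
\end{proof}

Now let $b=\sum_{i\geq2}k_iT_i$ with all $k_i\in\{0,\pm1\}$. By Lemmas \ref{monopole} and \ref{family}, there exists $L\in\mathcal L$ with $c_1(L)=b$ such that (\ref{dim}) is nonnegative for $\mathfrak s_0\otimes L$. Since $b_1(X)^G\leq2$ and $b_2^+(X)^G\geq2h+1$, this means that $\textrm{ind}^GD\geq h$. The ordinary index is $(8h+6+2)/8=h+1$, and the traces of $\tau$ and $\tau^{-1}$ are complex conjugate. Therefore
$$h\leq\textrm{ind}^GD\leq\frac{h+1+(p-1)|I(L)|}{p}.$$
So $|I(L)|\geq h-1$, and by Lemma \ref{surface}
\begin{equation}\label{big}
|J(L)|\geq\frac h2-18.
\end{equation}

The function $J$ is well-defined on the finite group $\mathcal L/p\mathcal L$, which maps onto $B'/pB'$ with at most 9 elements in each fiber. Since $p\leq3$, the above classes $b$ represent all of $B'/pB'$. Hence (\ref{big}) holds on at least one ninth of $\mathcal L/p\mathcal L$.

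On the other hand, different clusters define different characters of $\mathcal L/p\mathcal L$. By the orthogonality of characters and Lemma \ref{cluster}, the mean value of $|J|^2$ is
$$\sum_{\textrm{clusters}\ \mathcal C}\Big|\sum_{x\in\mathcal C}\lambda_x\Big|^2\leq\frac{36N}{9}\leq16h+56.$$
We conclude that
$$\Big(\frac h2-18\Big)^2\leq9(16h+56),$$
which is false for $h\geq699$.
\end{proof}

A nontrivial diffeomorphism of finite order has a power of prime order. Thus Theorems \ref{homeo}, \ref{large}, and \ref{small} complete the proof of Theorem \ref{main}.

\begin{rmk}
No attempt has been made to minimize $m$.

The fundamental group is used in Lemma \ref{action} to determine a sign, and more seriously in Lemma \ref{cup} to produce a fixed surface. The latter has no analogue for simply connected manifolds, since A. Edmonds \cite{Ed1} showed that every closed simply connected 4-manifold has a locally linear homologically trivial $\Bbb Z_p$-action with only isolated fixed points for each prime $p>3$. We do not know whether a closed simply connected 4-manifold can be smoothly asymmetric. For the background of this problem, see \cite{Ed2}.
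\end{rmk}

\end{document}
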